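# Landmark points are dense in the boundary of the Mandelbrot sets for fractal n-gons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that landmark points, the analogues of Misiurewicz points, are dense in the non-real boundary of the Barnsley–Harrington Mandelbrot set. This proves the conjecture of Calegari, Koch and Walker that algebraic points are dense in its boundary. The same holds for the Mandelbrot set of fractal $n$-gons for every $n$, and for zeros of power series with any finite set of real coefficients. We also prove that the boundary of each $n$-gon Mandelbrot set has Hausdorff dimension greater than one near every non-real point.

## 1. Introduction

Let $G\subset\mathbb C$ be finite, with $|G|\ge2$. Put
$$\mathcal P=\Big\{1+\sum_{k\ge1}a_kz^k: a_k\in G\Big\},\qquad X^G=\{\lambda\in\mathbb D: f(\lambda)=0\text{ for some }f\in\mathcal P\}.$$
Boundaries are taken in the open unit disc $\mathbb D$.

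For $n\ge2$ let $\xi=e^{2\pi\mathrm i/n}$. Let $\mathcal M_n$ be the set of $\lambda\in\mathbb D\setminus\{0\}$ for which the attractor of the maps $z\mapsto\lambda z+\xi^j$ is connected. By Bandt and Hung [BaH, Remark 3],
$$\mathcal M_n=X^{\Omega_n},\qquad \Omega_n=\{(\xi^j-\xi^k)/(1-\xi):0\le j,k<n\}.$$
In particular $\mathcal M_2=X^{\{-1,0,1\}}$ is the set of Barnsley and Harrington [BH].

### Previous results

The sets $\mathcal M_n$ are connected and locally connected (Bousch [Bo], Nakajima [N]). Every non-real point of $\mathcal M_n$ is a limit of interior points [BaH, CKW, HI].

Less is known about the boundary. Solomyak [So] proved that $\mathcal M_2$ is asymptotically self-similar at certain algebraic "landmark" points. Explicit boundary points of this kind appear in [So, CKW] and, for larger integer coefficient sets, in [E]. Calegari, Koch and Walker [CKW, §9] conjectured that algebraic points are dense in $\partial\mathcal M_2$.

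The obvious algebraic points do not help: Kewarth [K] recently showed that non-real roots in $\mathbb D$ of $\{-1,0,1\}$-polynomials are interior to $\mathcal M_2$. He also showed that $\partial\mathcal M_2$ has zero area. Espigulé [E] showed that certain parts of it have dimension less than two. I know of no previous lower bound for the dimension beyond the trivial bound one.

### New results

Call $\lambda$ a **landmark** if:

- exactly one $f\in\mathcal P$ vanishes at $\lambda$, and this zero is simple;
- the coefficients of $f$ are eventually periodic, and those in the period are vertices of $\operatorname{conv}G$.

At a landmark of $\mathcal M_2$, the two halves of the attractor meet in finitely many points, all with eventually periodic addresses. So the system is post-critically finite.

**Theorem A.** *Suppose that any two edges of $\operatorname{conv}G$ make an angle in $\pi\mathbb Q$, a segment counting as a single edge. Then the landmarks lying in $\partial X^G\setminus\mathbb R$ are dense in $\partial X^G\setminus\mathbb R$. For $n\ge3$, boundary landmarks are dense in all of $\partial\mathcal M_n$.*

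The hypothesis holds for every $\Omega_n$ and every real $G$. This includes the Littlewood set $X^{\{-1,1\}}$ and the Odlyzko–Poonen set $X^{\{0,1\}}$.

**Corollary 1.** *If moreover $G$ consists of algebraic numbers, then the algebraic points of $\partial X^G$ are dense in $\partial X^G$. In particular, the conjecture of Calegari, Koch and Walker holds.*

Finite contact between the two halves cannot be improved to one-point contact (compare the density question in [Si]).

**Corollary 2.** *The set $X^{\{-1,1\}}$ meets $\partial\mathcal M_2\setminus\mathbb R$ in a relatively nowhere dense set. Hence so does the set of parameters at which the two halves of the attractor meet in exactly one point.*

**Theorem B.** *Let $n\ge2$, and let $U$ be an open set that meets $\partial\mathcal M_n$, at a non-real point if $n=2$. Then*
$$\dim_H(\partial\mathcal M_n\cap U)>1.$$

The companion conjecture of [CKW], that holes accumulate at every non-real boundary point, is not settled here.

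### Method

Where $X^G$ has an outer normal, the tails of a vanishing series nearly maximize a linear form. We show that there are uncountably many such points (§3), and that all but countably many have a unique vanishing series (§4). A closing lemma then produces landmarks (§5).

For Theorem B we show that straight pieces of the boundary also force extremal coefficients (§6). There are too few extremal sequences for the boundary to be straight at most scales, and this raises its dimension (§7).

The rescaling in §2 follows Solomyak [So]. Extremal sequences appear in [BBBP, CW]. Section 6 adapts the traps of [CKW] and a nearest-point argument from [K]. Section 7 is a self-contained variant of the theorems on wiggly continua in [BJ, GJM].

## 2. Preliminaries

Throughout, $G$ satisfies the hypothesis of Theorem A and $X=X^G$.

We identify a sequence $a=(a_0,a_1,\dots)\in G^{\mathbb N}$ with the series $a(z)=\sum a_kz^k$. We write $\sigma$ for the shift of coefficients, and put $\Gamma_z=\{a(z):a\in G^{\mathbb N}\}$. The spaces $G^{\mathbb N}$ and $\mathcal P$ are compact under coefficientwise convergence, which implies locally uniform convergence in $\mathbb D$. Hence $X$ is closed in $\mathbb D$.

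The set $X$ has no isolated points. Indeed, changing one late coefficient of $f$ moves a given zero, and by Hurwitz's theorem moves it only slightly.

**Lemma 1.** *Let $f_j\to f$ in $\mathcal P$ and $\lambda_j\to\lambda\in\mathbb D$, with $f_j(\lambda_j)=0$. Let $k_j\to\infty$ and $\sigma^{k_j}f_j\to a$. Let $p_j$ be the part of $f_j$ of degree less than $k_j$. Then, for $z=\lambda_j+\lambda_j^{k_j}t$,*
$$z^{-k_j}p_j(z)\longrightarrow f'(\lambda)t-a(\lambda)\tag{1}$$
*locally uniformly in $t\in\mathbb C$. If $f'(\lambda)\neq0$, every point of $(a(\lambda)-\Gamma_\lambda)/f'(\lambda)$ is a limit of points of $\lambda_j^{-k_j}(X-\lambda_j)$.*

*Proof.* We have $(z/\lambda_j)^{k_j}\to1$ and $\lambda_j^{-k_j}f_j(z)\to f'(\lambda)t$, which gives (1). For $b\in G^{\mathbb N}$, apply Hurwitz's theorem to $z^{-k_j}p_j(z)+b(z)$ as a function of $t$, and note that $p_j+z^{k_j}b\in\mathcal P$. ∎

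Fix $\lambda\ne0$ and $v\ne0$. A sequence $a\in G^{\mathbb N}$ is **$v$-extremal** if $a(\lambda)$ maximizes $\operatorname{Re}(v\,\cdot)$ on $\Gamma_\lambda$. Equivalently, each $a_k$ maximizes $\operatorname{Re}(v\lambda^k\,\cdot)$ on $G$. A sequence is **extremal** if it is $v$-extremal for some $v$.

The index $k$ is a **tie** if the maximizer is not unique. In that case $\operatorname{Re}(v\lambda^ke)=0$ for an edge vector $e$ of $\operatorname{conv}G$. At all other indices $a_k$ is a vertex.

Call $\lambda$ **irrational** if $\arg\lambda\notin\pi\mathbb Q$. The hypothesis on $G$ gives:

> **(T)** If $\lambda$ is irrational, each $v$ has at most one tie. So two $v$-extremal sequences differ in at most one place.

## 3. Points with a normal

For $\lambda\in X\setminus\mathbb R$ and $|u|=1$ put
$$\beta_{\lambda,u}(r)=1-\frac{\operatorname{dist}(\lambda+ru,X)}{r},\qquad 0<r\le1.$$
Then
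$$|\beta_{\lambda,u}(r)-\beta_{\mu,w}(r)|\le|u-w|+|\lambda-\mu|/r.\tag{2}$$

Call $u$ a **normal** at $\lambda$ if $\beta_{\lambda,u}(r)\to0$ as $r\to0$. This forces $\lambda\in\partial X$. Let $\mathcal N$ be the set of such pairs $(\lambda,u)$, with the metric
$$|\lambda-\mu|+|u-w|+\|\beta_{\lambda,u}-\beta_{\mu,w}\|_\infty .$$
This space embeds in $\mathbb C^2\times C[0,1]$, so it is separable. Its part over any compact subset of $\mathbb D\setminus\mathbb R$ is complete. We will use the fact that a subset of a separable metric space has only countably many isolated points.

The metric is chosen to give the following half-plane property.

> **(H)** Suppose $(\lambda_j,u_j)\to(\lambda,u)$ in $\mathcal N$, $z_j\in X$, $s_j\to0^+$ and $(z_j-\lambda_j)/s_j\to t$. Then $\operatorname{Re}(\bar ut)\le0$.

Indeed, for each $R>0$ we have $\beta_{\lambda_j,u_j}(Rs_j)\to0$, so $|t-Ru|\ge R$. Now let $R\to\infty$.

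**Lemma 2.** *Let $(\lambda,u)\in\mathcal N$, and let $f\in\mathcal P$ vanish at $\lambda$.*

*(a) $f'(\lambda)\ne0$. Put $v_f=-\bar u/f'(\lambda)$.*

*(b) Suppose $(\lambda_j,u_j)\to(\lambda,u)$ in $\mathcal N$, $f_j\to f$ and $f_j(\lambda_j)=0$. Suppose $k_j\to\infty$, $\sigma^{k_j}f_j\to a$ and $(\lambda_j/|\lambda_j|)^{k_j}\to\omega$. Then $a$ is $v_f\omega$-extremal.*

*Proof.* (a) Suppose $f(z)\sim c(z-\lambda)^p$ with $p\ge2$. Choose $k_j\to\infty$ and $s_j\in\mathbb C$ with $cs_j^p=\lambda^{k_j}$, such that $\sigma^{k_j}f\to a$ and $s_j/|s_j|\to\omega$.

Given $b\in G^{\mathbb N}$, let $g_j$ be $f$ with its tail from index $k_j$ replaced by $b$. Then
$$\lambda^{-k_j}g_j(\lambda+s_jt)\to t^p+b(\lambda)-a(\lambda).$$
By Hurwitz's theorem and (H), every root $t$ of the limit has $\operatorname{Re}(\bar u\omega t)\le0$. The roots sum to zero, so equality holds for each of them. Hence $a(\lambda)-b(\lambda)$ lies on a line that does not depend on $b$. This is impossible: $\lambda$ is not real, and $\Gamma_\lambda$ contains a triple $x,\ x+d,\ x+\lambda d$ with $d\neq0$.

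(b) By Lemma 1 and (H), $\operatorname{Re}\big(v_f\omega(b(\lambda)-a(\lambda))\big)\le0$ for every $b$. ∎

**Lemma 3.** *There is no sequence $(\lambda_j,u_j)\to(\lambda,u)$ in $\mathcal N$ with $\lambda_j\neq\lambda$ and with $\lambda_j/|\lambda_j|$ equal to a fixed root of unity. Consequently, all but countably many points with a normal are irrational.*

*Proof.* Suppose there is such a sequence, and call the root of unity $\zeta$. It is not real. Choose $f_j$ vanishing at $\lambda_j$, and pass to a subsequence with $f_j\to f$. Put $v=v_f$.

There is $K$ such that, for all $j,k\ge K$, the $k$-th coefficient of $f_j$ maximizes $\operatorname{Re}(v\zeta^k\,\cdot)$ on $G$. Otherwise we could take violations with $j,k\to\infty$ along which both $\zeta^k$ and the coefficient are constant, contradicting Lemma 2(b).

It follows that the real power series $\Phi(t)=\operatorname{Re}(vf_j(t\zeta))$ is the same for all large $j$. Its zeros $|\lambda_j|$ accumulate at $|\lambda|$, so $\Phi\equiv0$. Therefore $\operatorname{Re}(v\zeta^kd)\le0$ for all $d\in G$ and $k\ge K$. Summing over a period shows that these are all equalities. Since $\zeta\notin\mathbb R$, we get $G=\{0\}$, a contradiction.

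The last assertion follows from separability. ∎

**Proposition 4.** *Every open set $U$ that meets $\partial X\setminus\mathbb R$ contains uncountably many points with a normal.*

*Proof.* We may assume that $\overline U$ is a compact subset of $\mathbb D\setminus\mathbb R$.

Let $N(\lambda)\subset S^1$ be the set of normals at $\lambda$. It is closed by (2). It is not all of $S^1$, by (H) and because $\lambda$ is not isolated in $X$. Let $\mathcal E\subset\mathcal N$ be the set of pairs for which $u$ is a boundary point of $N(\lambda)$ in $S^1$.

If $w\notin X$ is close to a point of $U\cap\partial X$, then a nearest point of $X$ to $w$ lies in $U$ and has a normal. So $\mathcal E$ has a point over $U$.

*Claim: every $(\lambda,u)\in\mathcal E$ is a limit in $\mathcal N$ of pairs in $\mathcal E$ whose first coordinate is not $\lambda$.*

Choose unit vectors $u_j'\to u$ outside $N(\lambda)$, and $r_j\to0^+$. Let $\lambda_j$ be a nearest point of $X$ to $w_j=\lambda+r_ju_j'$. Then $\lambda_j\ne\lambda$, since otherwise $u_j'$ would be a normal at $\lambda$.

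Every limit $t$ of $(\lambda_j-\lambda)/r_j$ satisfies $|t-u|\le1$ and, by (H), $\operatorname{Re}(\bar ut)\le0$. Hence $t=0$, and $\lambda_j-\lambda=o(r_j)$. So $u_j=(w_j-\lambda_j)/|w_j-\lambda_j|$ tends to $u$, and $\beta_{\lambda_j,u_j}$ vanishes on $(0,r_j/2]$ for large $j$. Using (2) for $r\ge r_j/2$, we conclude that $(\lambda_j,u_j)\to(\lambda,u)$ in $\mathcal N$.

Let $u_j^*$ be a boundary point of $N(\lambda_j)$. By (2), the claim will follow once we show that every limit point $\chi$ of $u_j/u_j^*$ equals $1$.

By Lemma 3, the orders of $\lambda_j/|\lambda_j|$ in $S^1$, possibly infinite, tend to infinity. Apply Lemma 2(b) to constant sequences at $\lambda_j$, once with the normal $u_j$ and once with $u_j^*$. It shows that $\operatorname{Re}(w\,\cdot)$ and $\operatorname{Re}((u_j/u_j^*)w\,\cdot)$ have a common maximizer on $G$, for all $w$ in a coset of the group generated by $\lambda_j/|\lambda_j|$. In the limit, $\operatorname{Re}(w\,\cdot)$ and $\operatorname{Re}(\chi w\,\cdot)$ have a common maximizer for every $w\in S^1$.

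Let $I$ be the closed arc of those $w$ for which a fixed vertex is a maximizer. In the interior of $I$ the maximizer is unique, so $\chi\operatorname{int}I\subset I$. As $I$ is a proper nondegenerate arc, $\chi=1$. This proves the claim.

Thus each fibre $\{\lambda=\text{const}\}$ is nowhere dense in $\overline{\mathcal E}$. By Baire's theorem, countably many fibres cannot cover the part of $\overline{\mathcal E}$ over $U$. ∎

## 4. Uniqueness of the series

**Proposition 5.** *At all but countably many points with a normal, exactly one element of $\mathcal P$ vanishes.*

*Proof.* Suppose not. By Lemma 3 there is an uncountable set $S\subset\mathcal N\times\mathcal P^2$ of quadruples $(\lambda,u,f,g)$ with $f\ne g$ and $f(\lambda)=g(\lambda)=0$, in which the points $\lambda$ are irrational and pairwise distinct.

Consider a convergent sequence $(\lambda_j,u_j,f_j,g_j)\to(\lambda,u,f,g)$ in $S$ with $\Delta_j=\lambda_j-\lambda\ne0$. We pass to subsequences freely.

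Suppose $k_j\to\infty$ and $k_j\Delta_j\to0$. Then $(\lambda_j/\lambda)^{k_j}\to1$. Let $\omega=\lim(\lambda/|\lambda|)^{k_j}$. By Lemma 2(b), both $\sigma^{k_j}f_j$ and $\sigma^{k_j}f$ tend to $v_f\omega$-extremal sequences. So (T) gives
$$\sigma^{k_j}(f_j-f)\to ez^i,\qquad \operatorname{Re}(v_f\omega\lambda^ie)=0,\tag{3}$$
where $i\ge 0$ and $e\in G-G$ is zero or parallel to an edge. The same holds for $g$.

*Step 1: the derivatives are related.* Let $k_j$ be the order of $f_j-f$ at $0$. It tends to infinity, and it is finite for large $j$ because $f(\lambda_j)\ne0$. We have
$$|\Delta_j|\asymp|f(\lambda_j)|=|(f_j-f)(\lambda_j)|=O(|\lambda_j|^{k_j}),$$
so (3) applies. The limit in (3) has a nonzero constant term, so it is a constant $e\neq0$. Thus $f'(\lambda)\Delta_j\sim-e\lambda^{k_j}$.

Likewise $g'(\lambda)\Delta_j\sim-e'\lambda^{k_j'}$. Hence $k_j'-k_j$ is eventually a constant $m\in\mathbb Z$, and
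$$g'(\lambda)=c\lambda^mf'(\lambda),\qquad c=e'/e,\quad\arg c\in\pi\mathbb Q.\tag{4}$$

So (4) holds at every non-isolated point of $S$, for one of countably many pairs $(c,m)$. Replace $S$ by an uncountable subset on which $(c,m)$ is constant. Exchanging $f$ and $g$ if necessary, assume $m\ge0$. Take a new convergent sequence as above, with terms and limit in this subset.

*Step 2: the relation cannot persist.* Put
$$h=g-cz^mf,\qquad h_j=g_j-cz^mf_j.$$
If $h\equiv0$, the constant terms force $m=0$ and $c=1$, so $f=g$. Hence $h$ has a zero of some finite order $p$ at $\lambda$. By (4), $h_j(\lambda_j)=h_j'(\lambda_j)=0$.

Let $l_j$ be the order of $h_j-h$ at $0$. As before, it is finite for large $j$ and tends to infinity. Since $|\Delta_j|^p\asymp|h(\lambda_j)|=O(|\lambda_j|^{l_j})$, we have
$$l_j\Delta_j\to0.\tag{5}$$

Apply (3) to $g$ at index $l_j$ and to $f$ at index $l_j-m$. This gives
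$$z^{-l_j}(h_j-h)\to e_1z^{i_1}-ce_2z^{i_2}.$$
If $e_1e_2\ne0$, then (3) and (4) show that $\lambda^{i_1-i_2}e_1/(ce_2)$ is real. As $\lambda$ is irrational, $i_1=i_2$. So in every case the limit is a monomial. Its constant term is nonzero, because the constant terms on the left lie in a finite set of nonzero numbers. The limit is therefore a nonzero constant.

Taking logarithmic derivatives at $\lambda_j$, we obtain
$$\frac{l_j}{\lambda_j}+o(1)=\frac{(h_j-h)'(\lambda_j)}{(h_j-h)(\lambda_j)}=\frac{h'(\lambda_j)}{h(\lambda_j)}\sim\frac p{\Delta_j}.$$
So $l_j\Delta_j\to p\lambda\neq0$, contradicting (5). ∎

## 5. Proof of Theorem A and the corollaries

Let $U\subset\mathbb D\setminus\mathbb R$ be open and meet $\partial X$. By Lemma 3 and Propositions 4 and 5, there is an irrational $\lambda\in U$ that has a normal and a unique vanishing series $f$.

Let $\Sigma$ be the set of extremal sequences for $\lambda$. It is compact and shift-invariant. If $s\in\Sigma$ and $b(\lambda)=s(\lambda)$, then $b$ is extremal for the same $v$. By (T) they differ in at most one place, and so $b=s$. By compactness there is $\eta>0$ such that
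$$|s(\lambda)-b(\lambda)|\ge3\eta\qquad(s\in\Sigma,\ b\in G^{\mathbb N},\ b_0\ne s_0).$$

Choose $L\ge1$ and a disc $V\subset U$ about $\lambda$ such that $|a(z)-b(\lambda)|<\eta/4$ whenever $z\in V$ and $a,b$ share their first $L$ entries. Call $a$ **good** if it shares its first $L$ entries with an element of $\Sigma$. For each good $a$ there is then a unit vector $v$ such that, for all $z\in V$ and $b\in G^{\mathbb N}$,
$$|a(z)-b(z)|>2\eta\ \text{ if }b_0\ne a_0,\qquad\operatorname{Re}\big(v(b(z)-a(z))\big)<\eta/2.\tag{6}$$

By Lemma 2(b), there is $N\ge 1$ such that $\sigma^kf$ is good for all $k\ge N$. By compactness and the uniqueness of $f$, we may shrink $V$ so that every element of $\mathcal P$ with a zero in $V$ agrees with $f$ below index $N$.

**Lemma 6 (closing lemma).** *Suppose $F\in\mathcal P$ vanishes at $\mu\in V$, and $\sigma^kF$ is good for all $k\ge N$. Then $F$ is the only element of $\mathcal P$ vanishing at $\mu$, and $\mu\in\partial X$.*

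*Proof.* Let $g\in\mathcal P$ vanish at $z\in V$. If $g$ and $F$ first differ at index $i$, then $i\ge N$, and (6) gives $|F(z)|>2\eta|z|^i$. Hence
$$|F(z)|\le2\eta|z|^k\ \Longrightarrow\ g\text{ and }F\text{ agree below index }k.\tag{7}$$
Taking $z=\mu$ proves uniqueness.

Let $v_k$ be the unit vector in (6) for $\sigma^kF$. By Hurwitz's theorem there are $z_k\to\mu$ with $F(z_k)=-\eta\bar v_kz_k^k$. If some $g\in\mathcal P$ vanished at $z_k\in V$, then (7) would give
$$(\sigma^kg-\sigma^kF)(z_k)=\eta\bar v_k,$$
contradicting (6). So $z_k\notin X$ for large $k$. ∎

**Proof of Theorem A.** For large $K$, replace the tail $\sigma^Kf$ by a sequence $s\in\Sigma$ with the same first $L$ entries. Beyond its tie, if it has one, $s$ consists of vertices.

Choose two equal blocks of length $L$ in that part of $s$, starting at positions $i<i'$. From position $i$ on, repeat $s_i\dots s_{i'-1}$ forever. This creates no new block of length $L$. So the resulting $F\in\mathcal P$ has $\sigma^kF$ good for all $k\ge N$.

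As $K\to\infty$ we have $F\to f$, so $F$ has a simple zero $\mu\in V$. By Lemma 6, $\mu$ is a landmark in $\partial X$.

Finally, $\xi\Omega_n=\Omega_n$, so rotation by $\xi$ preserves $\mathcal M_n$ and its landmarks. For $n\ge3$ it moves every nonzero real point off the real axis. This gives the last assertion. ∎

**Remark.** Solomyak's asymptotic self-similarity holds at all these points. Let $k\to\infty$ along a progression on which $\sigma^kF=a$ is constant. By Lemma 1 and (7), the sets $\mu^{-k}(X-\mu)$ converge to $(a(\mu)-\Gamma_\mu)/F'(\mu)$ in the disc $|F'(\mu)t|<2\eta$.

**Proof of Corollary 1.** An eventually periodic series in $\mathcal P$ is a nonzero rational function with algebraic coefficients. Its zeros are therefore algebraic.

By Theorem A, it remains to treat a small disc $D$, centred at a real point of $\partial X$, with $D\cap\partial X\subset\mathbb R$. Each open half of $D$ is either contained in $X$ or disjoint from $X$, and they are not both contained in $X$.

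If exactly one half is contained in $X$, then the real diameter lies in $\partial X$, and it contains rational points. If neither is, then $X\cap D\subset\partial X$. By Hurwitz's theorem, $X\cap D$ contains zeros of eventually constant series. ∎

**Proof of Corollary 2.** Let $G=\{-1,0,1\}$. In the proof of Theorem A, modify $s$ before making it periodic.

A block of $s$ of length $L$ that contains no tie begins the $v$-extremal sequences for an open arc of directions $v$. Since $\lambda$ is irrational, some $v$ in this arc has a tie at a later index. Continue from the block with the $v$-extremal sequence that has $0$ at the tie, and make it periodic beyond the tie.

The unique series at the resulting landmark has a zero coefficient. So a dense subset of $\partial\mathcal M_2\setminus\mathbb R$ misses the closed set $X^{\{-1,1\}}$.

If the two halves of the attractor meet in one point, that point is $0$ by symmetry. The parameter then lies in $X^{\{-1,1\}}$. ∎

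## 6. Straight pieces of the boundary

From now on $X=\mathcal M_n$. Put $H=\{\xi^j/(1-\xi):0\le j<n\}$, so that $G=H-H$. Let
$$A_z=\Big\{\sum_{k\ge0}h_kz^k:h_k\in H\Big\}.$$
This is a similar copy of the attractor, and $\Gamma_z=A_z-A_z$. For a word $w\in H^k$, the *piece* $A_z^w$ is $w(z)+z^kA_z$.

For $z\in X$, the set $A_z$ is a locally connected continuum [Ha]. Hence it is arcwise connected and locally arcwise connected.

Let $U$ be as in Theorem B. After a rotation if $n\ge3$, we may assume that $U$ meets $\partial X\setminus\mathbb R$. We fix $\lambda\in U\cap\partial X$ with the following properties.

1. $\lambda$ is irrational.
2. No element of $\mathcal P$ has a multiple zero at $\lambda$.
3. $A_\lambda$ is not an arc.
4. If $A_\lambda^w\cap A_\lambda^{w'}\ne\emptyset$, then $A_\mu^w\cap A_\mu^{w'}\neq\emptyset$ for all $\mu\in\partial X$ sufficiently near $\lambda$.

Such a point exists because each property is residual in $\partial X\setminus\mathbb R$:

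- For 1, each rational ray meets $\partial X\setminus\mathbb R$ in a nowhere dense set, by Lemma 3 and Proposition 4.
- For 2, the property is open and holds at landmarks.
- For 3, an arc invariant under rotation by $\xi$ forces $n=2$, since its endpoints are permuted. It must then contain the fixed point $0$, so Corollary 2 applies.
- For 4, each of the countably many intersection conditions defines a closed set, and the relative boundary of a closed set is nowhere dense.

**Lemma 7.** *Let $\ell$ be a line with points of $\Gamma_\lambda$ strictly on both sides. Then some $\tau\in\ell$ has a neighbourhood contained in $\Gamma_\mu$ for all $\mu\in\partial X$ near $\lambda$.*

*Proof.* Write $A=A_\lambda$ and $O_\tau=\{(x,y)\in A^2:x-y\ne\tau\}$.

*Step 1: $O_\tau$ is path-connected.* Take $(x,y)$ and $(x',y')$ in $O_\tau$. After moving $x'$ slightly, we may assume $(x',y)\in O_\tau$. By symmetry it suffices to join $(x,y)$ to $(x',y)$.

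Let $\alpha\subset A$ be an arc from $x$ to $x'$. Let $B$ be a path-connected neighbourhood of $y$ in $A$ with $\{x,x'\}\times B\subset O_\tau$. Since $B$ contains a similar copy of $A$, property 3 gives $y_1\in B$ with $y_1+\tau\notin\alpha$. Now move $y$ to $y_1$ in $B$, move $x$ along $\alpha$, and move $y_1$ back to $y$.

*Step 2: for some $\tau\in\ell$, there is a loop in $O_\tau$ along which $x-y$ has nonzero winding number about $\tau$.* Suppose not. Fix two points of $A^2$ whose differences $p$ and $q$ lie on opposite sides of $\ell$. For $\tau\in\ell$, let $I(\tau)$ be the change of $\arg(x-y-\tau)$ along a path in $O_\tau$ from the first to the second.

By assumption $I(\tau)$ does not depend on the path. It is continuous, since one path serves for all nearby $\tau$. It tends to $0$ at both ends of $\ell$, since $\Gamma_\lambda$ is bounded. But
$$I(\tau)\equiv\arg(q-\tau)-\arg(p-\tau)\pmod{2\pi},$$
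and a continuous branch of the right side changes by $\pm2\pi$ along $\ell$. This is a contradiction.

*Step 3: the loop persists.* Let $(x(t),y(t))$ be the loop from Step 2, and fix a large $k$. Subdivide the loop $x(t)$ so finely that consecutive points lie in intersecting pieces of level $k$.

For $\mu\in\partial X$ near $\lambda$, the corresponding pieces of $A_\mu$ still intersect, by property 4. They are small, path-connected and close to the original pieces. So $x(t)$, and likewise $y(t)$, is uniformly close to a loop in $A_\mu$. We obtain a loop in $A_\mu^2$ along which $x-y$ has nonzero winding number about every $\tau'$ in a fixed neighbourhood of $\tau$.

*Step 4: every such $\tau'$ lies in $\Gamma_\mu$.* Otherwise $\tau'\neq0$, and $x-y-\tau'$ has no zero on $A_\mu^2$. The winding number along any loop $(x(t),y(t))$ in $A_\mu^2$ is then the sum of those along $(x(t),y_0)$ and $(x_0,y(t))$, for any $x_0,y_0\in A_\mu$.

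Choose $y_0$ to maximize and $x_0$ to minimize $\operatorname{Re}(\overline{\tau'}\,\cdot)$ on $A_\mu$. Then $\operatorname{Re}(\overline{\tau'}(x-y-\tau'))<0$ on both loops, so both winding numbers vanish. This contradicts Step 3. ∎

**Lemma 8.** *In the setting of Lemma 1, with our fixed $\lambda$, suppose that every point of some line $\ell_0$ through $0$ is a limit of points of $\lambda_j^{-k_j}(\partial X-\lambda_j)$. Then $a$ is extremal.*

*Proof.* Otherwise $\Gamma_\lambda$ has points strictly on both sides of the line $\ell=a(\lambda)-f'(\lambda)\ell_0$. Let $\tau=a(\lambda)-f'(\lambda)t$ be the point given by Lemma 7.

Choose $z_j\notin X$ with $\lambda_j^{-k_j}(z_j-\lambda_j)\to t$. Let $\mu_j\in\partial X$ be a nearest point of $X$ to $z_j$, and put $\delta_j=|z_j-\mu_j|$.

By (1), $-z_j^{-k_j}p_j(z_j)\to\tau$. So for large $j$ this number equals $b_j(\mu_j)$ for some $b_j\in G^{\mathbb N}$. Then $g_j=p_j+z^{k_j}b_j$ lies in $\mathcal P$, tends to $f$, and satisfies
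$$g_j(z_j)=z_j^{k_j}\big(b_j(z_j)-b_j(\mu_j)\big)=o(\delta_j).$$
Hence $\delta_j^{-1}g_j(z_j+\delta_jw)\to f'(\lambda)w$ locally uniformly in $w$. By Hurwitz's theorem, $g_j$ has a zero within $o(\delta_j)$ of $z_j$. This contradicts the definition of $\delta_j$. ∎

Say that a set $Y$ is **$\varepsilon$-straight at $(x,s)$** if some segment of length $2s/\varepsilon$ with midpoint $x$ lies within distance $\varepsilon s$ of $Y$. Let $E(Y,\varepsilon,\theta)$ be the set of $x\in Y$ for which
$$\{i\in\mathbb N:Y\text{ is not }\varepsilon\text{-straight at }(x,2^{-i})\}$$
has lower density less than $\theta$.

**Proposition 9.** *There are $\varepsilon,\theta\in(0,1)$ and a disc $V\subset U$ about $\lambda$ such that $\dim_H\big(V\cap E(\partial X,\varepsilon,\theta)\big)\le1/2$.*

*Proof.* By property 2 and compactness, we can choose $V$ and $c_0>0$ so that
$$|g(x)-g(x')|\ge c_0|x-x'|\qquad(x,x'\in V)$$
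for every $g\in\mathcal P$ with a zero in $V$. We also arrange $|\lambda|/2\le|x|\le R<1$ on $V$. Then the first $N$ coefficients of $g$ confine its zero in $V$ to a set of diameter $O(R^N)$. Below, $C$ denotes constants depending only on $G$, $\lambda$ and $R$.

Fix a large $L$. Call a word of length $L$ an *extremal block* if it begins an extremal sequence. Only $O(L)$ directions $v$ have a tie below index $L$, and the block is constant on the arcs between these directions. So, by (T), there are at most $CL$ extremal blocks.

By Lemma 8 and compactness, we can shrink $V$ and choose $\varepsilon$ and $k_0$ with the following property. Suppose that $g\in\mathcal P$ vanishes at $x\in V$, that $k\ge k_0$, and that $\partial X$ is $\varepsilon$-straight at $(x,2^{-i(k)})$, where $i(k)=\lfloor k\log_2(1/|x|)\rfloor$. Then $\sigma^kg$ begins with an extremal block.

Put $\theta=1/L$. Let $x\in V\cap E(\partial X,\varepsilon,\theta)$ and $g(x)=0$. The map $k\mapsto i(k)$ has bounded fibres and linear growth. So for infinitely many $N$, all but $CN/L$ of the indices $k\le N$ begin an extremal block of $g$.

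For such $N$, read the first $N$ coefficients from left to right, taking an extremal block when possible and a single coefficient otherwise. This takes at most $CN/L$ steps, each with at most $CL$ possibilities. So these coefficients form one of at most
$$(CL)^{CN/L}\le R^{-N/3}$$
words, provided $L$ was chosen large enough. Since $\sum_NR^{-N/3}(R^N)^{1/2}<\infty$, the dimension bound follows. ∎

## 7. Proof of Theorem B

**Proposition 10.** *Let $J\subset\mathbb C$ be a nondegenerate continuum and let $\varepsilon,\theta\in(0,1)$. If $\dim_HE(J,\varepsilon,\theta)\le1/2$, then $\dim_HJ>1$.*

*Proof.* Put $c=1/240$, and choose $K$ with $cK^{\theta/2}\ge2$. Let $m$ be large, and put $\rho=2^{-m}$.

*Claim.* For every $x\in J$ and every dyadic $r<\operatorname{diam}J$, there is a $4\rho r$-separated set $S\subset J\cap\overline B(x,r/2)$ of one of two kinds.

- *Rich:* $|S|\ge K/\rho$.
- *Flat:* $|S|\ge c/\rho$, and for every $y$ within $\rho r$ of $S$, the set $J$ is $\varepsilon$-straight at $(y,2^{-i}r)$ for all but $\theta m/2$ values of $i\in\{1,\dots,m\}$.

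To prove the claim, rescale so that $r=1$. The component of $J\cap\overline B(x,1/2)$ containing $x$ reaches the boundary circle. Let $S_0$ be a maximal $4\rho$-separated subset of this component. If $S_0$ is rich, we are done.

Otherwise, connectedness gives a polygonal path through distinct points of $S_0$, with steps at most $8\rho$, whose endpoints are at least $1/3$ apart. Parametrize it by arc length as $\gamma:[0,T]\to\mathbb C$, so that $T\le8K$. Extend $\gamma$ to $\mathbb R$ by constants. Every point of $\gamma$ is within $4\rho$ of $S_0$.

Let $\Pi$ be the orthogonal projection onto the line through the endpoints. Put
$$\kappa=\frac1{10(8K+2)},\qquad\delta=\frac{\kappa\varepsilon^2}8,\qquad s_i=\frac{4\cdot2^{-i}}{\kappa\varepsilon}.$$
We discard two sets of times.

*Slow times.* Let $O$ be the union of the intervals $(t-s,t+s)$, with $t\in[0,T]$ and $s\le1$, whose image under $\gamma$ has diameter less than $\kappa s$. Any compact subset of $O$ is covered by finitely many of these intervals with multiplicity at most two. Hence $\Pi\gamma(O)$ has length at most $\kappa(T+2)\le1/10$.

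*Bent times.* For $|h|\le1$ put
$$D_h(t,s)=\frac{\gamma(t+hs)-\gamma(t)-h\,(\gamma(t+s)-\gamma(t))}s .$$
As a function of $t$, this is obtained from $\gamma'$ by a Fourier multiplier of size $O(\min(|sy|,|sy|^{-1}))$ at frequency $y$. Plancherel's theorem gives
$$\sum_i\int_{\mathbb R}\int_{-1}^1|D_h(t,s_i)|^2\,dh\,dt=O(T).$$

Call $(t,i)$ *bent* if $\sup_h|D_h(t,s_i)|>\delta$. Since $D_h$ is $2$-Lipschitz in $h$, the inner integral is then at least a constant times $\delta^3$. So the set of $t$ that are bent for more than $\theta m/4$ values of $i$ has measure $O(K\delta^{-3}/(\theta m))$. This is at most $1/10$ for large $m$. We discard this set too.

The remaining times have an image under $\Pi\gamma$ of length more than $1/10$. So we can choose at least $c/\rho$ of them with $12\rho$-separated images under $\gamma$. Move each image by at most $4\rho$ to a point of $S_0$, and call the resulting set $S$.

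Let $t$ be a chosen time. Suppose that $(t,i)$ is not bent, that $s_i\le1$, and that $2^{-i}\ge18\rho/\varepsilon$. For large $m$, these conditions exclude at most $\theta m/2$ values of $i\le m$. Since $t\notin O$ and $\delta\le\kappa/4$,
$$|\gamma(t+s_i)-\gamma(t)|\ge\kappa s_i/4=2^{-i}/\varepsilon .$$
So a segment of half-length $2^{-i}/\varepsilon$ centred at $\gamma(t)$ lies within $\delta s_i+4\rho$ of $J$. After a translation by at most $5\rho$, it lies within $\varepsilon2^{-i}/2+9\rho\le\varepsilon2^{-i}$ of $J$. Thus $S$ is flat, and the claim is proved.

*The measure.* Start with a closed disc centred on $J$, of dyadic radius $r_0<\operatorname{diam}J$. Repeatedly replace each disc $\overline B(x,r)$ by the discs of radius $\rho r$ centred at the points of $S$, dividing its mass equally among them. The discs are nested, and discs of the same generation are at least twice their radius apart. This defines a probability measure $\nu$ on $J$.

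For $x\in\operatorname{supp}\nu$, let $R_j(x)$ be the number of rich steps among the first $j$ steps leading to $x$. Then
$$\nu\big(B(x,r_0\rho^j)\big)\le\rho^jc^{-j}K^{-R_j(x)}.\tag{8}$$
We may assume $\rho\le c^4$. Then (8) gives $\nu(B(x,r))=O(r^{3/4})$, so $E(J,\varepsilon,\theta)$ is $\nu$-null.

The first $j$ steps span $jm$ dyadic scales, and $J$ fails to be $\varepsilon$-straight at $x$ on at most $mR_j(x)+\theta mj/2$ of them. Hence $\liminf_j R_j(x)/j\ge\theta/2$ for $\nu$-almost every $x$. By (8) and the choice of $K$, the lower local dimension of $\nu$ is at least $1+1/m$ almost everywhere. Therefore $\dim_HJ\ge1+1/m$. ∎

**Proof of Theorem B.** Take $V$, $\varepsilon$ and $\theta$ from Proposition 9. The disc $V$ contains points outside $X$. It also contains interior points of $X$, since every non-real point of $\mathcal M_n$ is a limit of interior points [BaH, CKW, HI].

So $\partial X$ separates $V$, and therefore $\partial X\cap V$ contains a nondegenerate continuum $J$. We have
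$$E(J,\varepsilon,\theta)\subset V\cap E(\partial X,\varepsilon,\theta).$$
Propositions 9 and 10 now give $\dim_H(\partial X\cap U)\ge\dim_HJ>1$. ∎

## References

- [BaH] C. Bandt and N. V. Hung, *Fractal n-gons and their Mandelbrot sets*, Nonlinearity 21 (2008), 2653–2670.
- [BBBP] F. Beaucoup, P. Borwein, D. W. Boyd and C. Pinner, *Power series with restricted coefficients and a root on a given ray*, Math. Comp. 67 (1998).
- [BH] M. F. Barnsley and A. N. Harrington, *A Mandelbrot set for pairs of linear maps*, Physica D 15 (1985), 421–432.
- [BJ] C. J. Bishop and P. W. Jones, *Wiggly sets and limit sets*, Ark. Mat. 35 (1997).
- [Bo] T. Bousch, *Sur quelques problèmes de dynamique holomorphe*, thesis, Orsay, 1992; *Connexité locale et par chemins hölderiens pour les systèmes itérés de fonctions*, preprint, 1993.
- [CKW] D. Calegari, S. Koch and A. Walker, *Roots, Schottky semigroups, and a proof of Bandt's conjecture*, Ergodic Theory Dynam. Systems 37 (2017), 2487–2555.
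- [CW] D. Calegari and A. Walker, *Extreme points in limit sets*, Proc. Amer. Math. Soc. 147 (2019).
- [E] B. Espigulé, *Quadratic integers in the connectedness loci of collinear fractals*, arXiv:2612.00498.
- [GJM] J. Graczyk, P. W. Jones and N. Mihalache, *Metric properties of mean wiggly continua*, preprint, 2012.
- [Ha] M. Hata, *On the structure of self-similar sets*, Japan J. Appl. Math. 2 (1985), 381–414.
- [HI] Y. Himeki and Y. Ishii, *$\mathcal M_4$ is regular-closed*, Ergodic Theory Dynam. Systems 40 (2020), 213–220.
- [K] J. Kewarth, *Boundary and interior of root sets of power series*, arXiv:2610.36279.
- [N] Y. Nakajima, *Mandelbrot set for fractal n-gons and zeros of power series*, Topology Appl. 350 (2024), 108918.
- [Si] S. Silvestri, *Sierpiński gaskets Julia set and postcritically finite fractals*, arXiv:2611.30261.
- [So] B. Solomyak, *On the "Mandelbrot set" for pairs of linear maps: asymptotic self-similarity*, Nonlinearity 18 (2005), 1927–1943.
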